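\documentclass[twoside,10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb A}
\def\PP{\mathbb P}
\def\O{\mathcal O}
\def\m{\mathfrak m}
\def\cond{\mathfrak c}
\def\bt{\mathbf t}
\def\Kb{\overline K}

\title{On Embeddings of Affine Spaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $k$ is an infinite field of positive characteristic and $n\geq d+6$, then any closed embedding of $\A^d_k$ in $\A^n_k$ is carried to the standard linear embedding by a tame automorphism of $\A^n_k$. The classical theorem of Jelonek, Kaliman, Nori and Srinivas requires $n\geq 2d+2$.
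\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $R$ be an affine algebra over a field $k$. A unimodular row $a$ of length $r+1$ over $R$ determines a stably free module of rank $r$. It also determines a closed embedding $t\mapsto ta$ of the line $\A^1_R$ in $\A^{r+1}_R$. The module is free exactly when some $R$-automorphism of $\A^{r+1}_R$ carries this line to a coordinate axis, so the cancellation theorems can be read as theorems on straightening lines.

By the theorem of Bass \cite{Bass}, the line can be straightened if $r>\dim R$. When $k$ is algebraically closed, Suslin \cite{Suslin77} reached $r=\dim R$. Fasel, Rao and Swan \cite{FRS} then reached $r=\dim R-1$, for $R$ normal (smooth in dimension three) and $r!\in k^\times$. The examples of Mohan Kumar \cite{MK} show that one cannot go further in general. For a polynomial ring $R$, however, Quillen \cite{Quillen} and Suslin \cite{Suslin76} proved that the dimension of $R$ plays no role at all.

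The nonlinear form of this last theorem is the \emph{embedding problem} (see \cite{Kraft}). A closed embedding $f:\A^d_k\to\A^n_k$ is called \emph{rectifiable} if $\varphi\circ f(x)=(x,0)$ for some automorphism $\varphi$ of $\A^n_k$. The problem is to find the pairs $(d,n)$ for which every embedding is rectifiable.

Some condition on the codimension is needed. Lines in the plane are rectifiable in characteristic zero \cite{AM,Suzuki}, but not in positive characteristic \cite{Segre,Nagata}. A non-rectifiable $\A^3\subset\A^4$ over $\mathbb C$ was announced recently \cite{OpenAI}, and over $\mathbb R$ there are knotted lines in $\A^3$ \cite{Shastri}.

The general positive result is the counterpart of the theorem of Bass. After work of Craighero \cite{Craighero}, it was shown by Jelonek, Kaliman, Nori and Srinivas \cite{Jelonek,Kaliman,Srinivas} that every embedding is rectifiable if $n\geq 2d+2$. This is still the bound recorded in the recent account \cite{ADWW}. For $n=2d+1$ over $\mathbb C$, a rectification by holomorphic automorphisms is known \cite{FS}.

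The natural counterpart of the Quillen--Suslin theorem would be a bound on the codimension which does not depend on $d$. Topology suggests the same, since spheres are unknotted in codimension at least three by the theorems of Stallings \cite{Stallings} and Zeeman \cite{Zeeman}. In this article we prove such a bound in positive characteristic (Theorem \ref{main} in the text).

\begin{thm*}
Let $k$ be an infinite field of positive characteristic and let $n\geq d+6$. Then every closed embedding $\A^d_k\to\A^n_k$ is rectifiable by a tame automorphism of $\A^n_k$.
\end{thm*}

Our method combines two classical arguments, whose main points we now recall.
\begin{enumerate}[$\bullet$]
\item One coordinate of an embedding may be changed by any polynomial in the others. If $n\geq 2d+2$, the other coordinates can be assumed to form an embedding, and the change is then arbitrary. This is the basis of \cite{Kaliman,Srinivas}.
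\item In the solutions of Serre's problem, one has a family depending on a parameter $t$. One shows that $t$ can be shifted by any multiple of certain elements of the base ring, and that these elements generate the unit ideal. A partition of unity then leads from $t=0$ to $t=1$.
\end{enumerate}
When $n<2d+2$, a projection of the embedding has double points, and a coordinate can be changed freely only away from them. We work around the double points by a partition of unity on $\A^d$ itself. The steps are the following.
\begin{enumerate}[$\bullet$]
\item The family $f(tx)/t$, used by Asanuma \cite{Asanuma}, joins $f$ to a linear embedding. We compose it with generic automorphisms depending on $t$, and obtain a family $F(x,t)$.
\item We let each point have its own time, that is, we consider the maps $F(x,b(x))$ for functions $b$ on $\A^d$. Two points \emph{collide} if, at suitable times, they have the same image under one of finitely many auxiliary maps.
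\item Suppose that $b$ and $b'$ can be recovered from the auxiliary maps, and that $b'-b$ vanishes to high order along the relevant double points. Then $F(x,b(x))$ and $F(x,b'(x))$ differ by a tame automorphism.
\item If $n\geq d+6$, collisions generate a finite equivalence relation on $\A^d$, whose classes have at most $d+1$ points. The main difficulty is to control collisions at infinite time.
\item In characteristic $p$, a finite equivalence relation has a quotient by a theorem of Koll\'ar \cite{Kollar12}. A partition of unity on this quotient, raised to a large power of $p$, provides the required functions $b$.
\end{enumerate}
The idea that chains of self-intersections become shorter at each step, and so terminate, goes back to Zeeman's sunny collapsing \cite{Zeeman}.

The paper is arranged as follows. Section \ref{time} contains the algebraic criterion on which everything rests. In Section \ref{generic} we construct the family $F$ and prove its general position properties. Section \ref{collisions} shows that collisions generate a finite equivalence relation, and Section \ref{partition} produces the partition of unity. The main theorem is proved in Section \ref{principal}, together with consequences for automorphisms and for Asanuma's algebras.

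We stress that the theorem does not cover characteristic zero, finite fields, or codimensions $2$ to $5$. The characteristic is used only in Section \ref{frobenius}, but it is used there in an essential way.

\subsection{Conventions}
We identify a morphism $\A^d_K\to\A^n_K$ with an $n$-tuple of elements of $K[x]=K[x_1,\ldots,x_d]$. It is a closed embedding if and only if this tuple generates $K[x]$. An automorphism of $\A^n_K$ is \emph{elementary} if it adds to one coordinate a polynomial in the others. It is \emph{tame} if it is a product of linear and elementary automorphisms. We write $u\sim v$ if the tuples $u$ and $v$ differ by a tame automorphism. A tuple is \emph{generic} over a field if its entries are algebraically independent over that field. A set of negative dimension is empty.

A \emph{valued field} is an algebraically closed field $\Omega$ with a valuation ring $(\O,\m)$ containing the ground field. A point of $\Omega^m$ is \emph{bounded} if it lies in $\O^m$. It then has a \emph{reduction} modulo $\m$. We use the following standard facts.
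\begin{enumerate}[$\bullet$]
\item A morphism of affine varieties is finite if and only if every $\Omega$-point with bounded image is bounded, for all $\Omega$.
\item The points of the closure of a constructible set are the reductions of its points over valued fields.
\item A nontrivial valuation on a field of transcendence degree $m$ over the ground field has a residue field of transcendence degree at most $m-1$.
\item The ring $\O$ is henselian.
\end{enumerate}

\section{Time functions}\label{time}

Let $K$ be a field, $A=K[x]$ and $F\in A[t]^n$. For $b\in A$, we write $F(b)\in A^n$ for the tuple $F(x,b(x))$.

Consider a pair $\mu=(L,i)$ with $L\in GL_n(K)$ and $1\leq i\leq n$. Put
$$I_1=\{1,\ldots,i-1\},\qquad I_2=\{i+1,\ldots,n\}.$$
The \emph{blocks} of $\mu$ are the indices $\beta\in\{1,2\}$ with $I_\beta\neq\emptyset$. For a set $J$ of blocks, $I_J$ is the union of the $I_\beta$ with $\beta\in J$. We write $L_I$ for the matrix formed by the rows of $L$ indexed by $I$. We take one time variable $t_\beta$ for each block, and denote the list of these variables by $\bt$.

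\begin{defin}
The \emph{mixed map} of $\mu$ is the $(n-1)$-tuple
$$M_\mu(x,\bt)=\bigl(L_{I_\beta}F(x,t_\beta)\bigr)_\beta .$$
We denote by $B_\mu\subset A[\bt]$ the $K$-algebra generated by its entries, and we put
$$\cond_\mu=\{u\in A\mid uA[\bt]\subset B_\mu[\bt]\}.$$
\end{defin}

Here $B_\mu[\bt]$ is the subalgebra of $A[\bt]$ generated by $B_\mu$ and $\bt$. The ideal $\cond_\mu$ is the intersection of $A$ with the conductor of this subalgebra.

\begin{lem}\label{shift}
Let $L\in GL_n(K)$ and $b,b'\in A$. Suppose that $b,b'\in B_{(L,i)}$ and $b'-b\in\cond_{(L,i)}$ for every $i$. Then $F(b)\sim F(b')$.
\end{lem}

\begin{proof}
Put $y=LF$. It suffices to show that for each $i$ the tuples
$$\bigl(y_1(b'),\ldots,y_{i-1}(b'),y_i(b),y_{i+1}(b),\ldots,y_n(b)\bigr),$$
$$\bigl(y_1(b'),\ldots,y_{i-1}(b'),y_i(b'),y_{i+1}(b),\ldots,y_n(b)\bigr)$$
differ by an elementary automorphism. Let $B\subset A$ be the algebra generated by their $n-1$ common entries.

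The substitution $t_1=b'$, $t_2=b$ maps $B_{(L,i)}$ onto $B$ and is the identity on $A$. Hence $b,b'\in B$, and the substitution maps $B_{(L,i)}[\bt]$ into $B$ as well. It follows that $(b'-b)A\subset B$. Since $y_i(b')-y_i(b)$ is a multiple of $b'-b$, it belongs to $B$.
\end{proof}

\begin{cor}\label{criterion}
Let $L_1,\ldots,L_r\in GL_n(K)$. Suppose that there are $u_1,\ldots,u_r\in A$ with $\sum u_\nu=1$ such that
$$u_\nu\in\cond_{(L_\nu,i)}\quad\text{and}\quad u_\nu\in B_{(L_{\nu'},i)}\qquad\text{for all }\nu,\nu',i.$$
Then $F(0)\sim F(1)$.
\end{cor}

\begin{proof}
Apply Lemma \ref{shift} with $L=L_\nu$, $b=u_1+\cdots+u_{\nu-1}$ and $b'=b+u_\nu$.
\end{proof}

\section{A generic family of embeddings}\label{generic}

From here to the end of Section \ref{partition}, $k$ is an infinite field, $d\geq 2$, $n\geq d+6$ and $X=\A^d$. We fix a closed embedding $f:X\to\A^n$ over $k$ with $f(0)=0$. We also put
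$$m_0=d(d+2)+4(d+1),\qquad N=4d+8,\qquad r=2d+1.$$

\subsection{Two families of automorphisms}
The following device is used in the same way in \cite[\S1]{AFKKZ}. We include a proof because the characteristic is arbitrary here.

\begin{lem}\label{amplify}
Let $(\Psi_a)_{a\in\A^\gamma}$ be an algebraic family of automorphisms of a smooth variety $V$. Suppose that $a\mapsto\Psi_a(v)$ is smooth at $0$ for every geometric point $v$. Then, for every $v$, the map
$$(a_1,\ldots,a_m)\mapsto\Psi_{a_m}\circ\cdots\circ\Psi_{a_1}(v)$$
is smooth outside a closed subset of codimension at least $m$.
\end{lem}

\begin{proof}
Put $v_j=\Psi_{a_j}\circ\cdots\circ\Psi_{a_1}(v)$. The differential is surjective as soon as $a\mapsto\Psi_a(v_{j-1})$ is smooth at $a_j$ for one index $j$. Once $a_1,\ldots,a_{j-1}$ are fixed, this fails only for $a_j$ in a proper closed subset of $\A^\gamma$. So the locus where it fails for every $j$ has dimension at most $m(\gamma-1)$.
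\end{proof}

\begin{lem}\label{families}
The following objects exist over $k$.
\begin{enumerate}[(i)]
\item A morphism $E:\A^{\gamma_1}\to SL_d$ which is smooth outside a closed subset of codimension at least $2$.
\item A family $(\Phi_a)_{a\in\A^{\gamma_2}}$ of tame automorphisms of $\A^n$ such that, for any distinct geometric points $p_1,\ldots,p_m$ with $m\leq d+2$, the map $a\mapsto(\Phi_a(p_j))_j$ is smooth outside a closed subset of codimension greater than $m_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), choose square-zero matrices $N_j$ of rank one which span $\mathfrak{sl}_d$. Apply Lemma \ref{amplify} to left multiplication by $\prod_j(1+a_jN_j)$ on $SL_d$.

For (ii), we may assume $m=d+2$. Let $V$ be the variety of $m$-tuples of distinct points of $\A^n$. Consider the shears $y\mapsto y+aQ(y)v$, where $v\in k^n$ and $Q$ is a polynomial invariant under translation along $v$. These are tame.

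Given a point $(p_j)$ of $V$, choose a basis of $k^n$ consisting of vectors $v$ not parallel to any $p_j-p_l$. For each such $v$, the invariant polynomials separate the $p_j$. So the vector fields $Qv$ span the tangent space of $V$ at $(p_j)$. Spanning is an open condition, hence finitely many of these fields span the tangent space at every point of $V$. Apply Lemma \ref{amplify} to the product of the corresponding shears.
\end{proof}

\subsection{The family $F$}
Put $f_t(x)=f(tx)/t\in k[x,t]^n$. Write $x_j=q_j(f)$, where $q_j$ is a polynomial without constant term. Then $x_j=q_j(tf_t)/t$, which is a polynomial in $t$ and $f_t$. So $f_t$ is a closed embedding for every $t$, with $f_1=f$ and $f_0$ linear.

Let $H$ be the affine space of quadruples $h=(a,e,g,G)$ of polynomial maps
$$a:\A^1\to\A^{\gamma_2},\qquad e:\A^1\to\A^{\gamma_1},\qquad g:\A^1\to\A^d,\qquad G:\A^1\to\A^n,$$
where $a,e,g$ have degree at most $N$ and $G$ has degree at most $N'$. For $h\in H$, put
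\begin{equation}\label{defF}
\psi_t(x)=E(e(t))\,(x+g(t)),\qquad F(x,t)=\Phi_{a(t)}\bigl(f_t(\psi_t(x))\bigr)+G(t).
\end{equation}
The integer $N'$ is chosen larger than the degree in $t$ of $\Phi_{a(t)}(f_t(\psi_t(x)))$, for all $a,e,g$. The map $(F,t):X\times\A^1\to\A^n\times\A^1$ is a closed embedding for every $h$.

Let $K$ be the function field of $H\times(GL_n)^r$ and let $(h,L_1,\ldots,L_r)$ be the generic point. Unless we say otherwise, $F$ is formed with this $h$, and $\mu$ denotes one of the pairs $(L_\nu,i)$. The coefficients of $a$ in degrees at most $N-4$ will be called \emph{low}. They are coordinates on an affine space $H^\flat$. We let $K^\sharp\subset K$ be the field generated over $k$ by all the other coordinates of $H\times(GL_n)^r$.

Every entry of $L_\nu F$ has the form $ct^{N'}+(\text{terms of lower degree in }t)$ with $c\in K^\times$. So, over a valued field extending $K$:
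\begin{equation}\label{monic}
\text{if $x$ is bounded, an entry of $L_\nu F(x,t)$ is bounded if and only if $t$ is.}
\end{equation}

\subsection{Basic computations}

\begin{lem}\label{finite}
The morphisms $F$ and $M_\mu$ are finite.
\end{lem}

\begin{proof}
Write $F=F'+wt$, where $w$ is the coefficient of $t$ in $G$. Let $K_1$ be the field generated over $k$ by the other coefficients of $h$. Suppose that $F(x,t)$ is bounded and $(x,t)$ is not. As $(F',t)$ is a closed embedding, $t$ is unbounded. Then $w$ is the reduction of $-F'(x,t)/t$, so it lies in the residue field of $K_1(x,t)$. This field has transcendence degree at most $d<n$ over $K_1$, whereas $w$ is generic over $K_1$. This contradiction shows that $F$ is finite.

Suppose now that $M_\mu(x,\bt)$ is bounded, where $\mu=(L,i)$. By \eqref{monic} it suffices to show that $x$ is bounded. If it is not, each vector $F(x,t_\beta)$ is unbounded. Divide it by a coordinate of largest absolute value and reduce. We obtain a nonzero vector annihilated by the rows of $L_{I_\beta}$.

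Thus $n-1$ rows of $L$ each satisfy a nontrivial linear equation over the residue field of $k(h,x,\bt)$. As $L$ is generic over $k(h)$, this residue field has transcendence degree at least $n-1$ over $k(h)$. But its transcendence degree is at most $d+1$, a contradiction.
\end{proof}

\begin{lem}\label{count}
Let $C$ be a variety over $\overline{K^\sharp}$ of dimension at most $m_0$. Suppose that $C$ parametrizes, by morphisms, at most $d+2$ pairwise distinct points of $X$ and at most $4d+4$ times. Consider a system of linear equations, with coefficients in $K^\sharp$, in the values of $F$ at these points and times. Suppose that for each $c\in C$ the system has rank at least $\rho$, when the values at distinct pairs $(x,t)$ are treated as independent unknowns. Then its solution set in $C(\Kb)$ has dimension at most $\dim C-\rho$.
\end{lem}

\begin{proof}
Let the low coefficients vary in $H^\flat$, and fix $c$. Since $N-4=4d+4$, the values of $a$ at the distinct times of $c$ depend on the low coefficients through an affine linear surjection. The maps $f_t\circ\psi_t$ are injective. By Lemma \ref{families}(ii), the map sending a point of $H^\flat$ to the list of values of $F$ is therefore smooth outside a closed subset of codimension greater than $m_0$.

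So the solution set in $C\times H^\flat$ is the union of a part of dimension at most $\dim C+\dim H^\flat-\rho$ and a part of dimension less than $\dim H^\flat$. Now take the generic fibre over $H^\flat$.
\end{proof}

\begin{defin}
Let $\mu=(L,i)$ and let $J$ be a set of blocks. A \emph{$J$-collision} consists of two points $x\neq x'$ of $X$ and of times $t_\beta,t'_\beta$ for $\beta\in J$, such that
\begin{equation}\label{collide}
L_{I_\beta}\bigl(F(x,t_\beta)-F(x',t'_\beta)\bigr)=0\qquad(\beta\in J).
\end{equation}
When $J$ is the set of all blocks, we simply speak of a \emph{collision}. The equations then read $M_\mu(x,\bt)=M_\mu(x',\bt')$.
\end{defin}

\begin{cor}\label{pairs}
The $J$-collisions form a variety of dimension at most $2d+2|J|-|I_J|$. There is no collision with $x=0$.
\end{cor}

\begin{proof}
The rows of $L$ are independent and $x\neq x'$, so the system \eqref{collide} has rank $|I_J|$. Apply Lemma \ref{count}. For $x=0$ and all blocks, the bound is $d+4-(n-1)<0$.
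\end{proof}

\section{The collision relation}\label{collisions}

Let $R_\mu\subset X\times X$ be the closure of the set of pairs $(x,x')$ occurring in a collision for $\mu=(L,i)$. It is symmetric and defined over $k(h,L)$.

\subsection{Finiteness}

\begin{prop}\label{proper}
Over a valued field extending $K$, there is no collision in which $x$ is bounded and $x'$ is unbounded. Consequently, both projections $R_\mu\to X$ are finite.
\end{prop}

\begin{proof}
Suppose that such a collision is given. We shall modify $(h,L)$ by elements of $\m$ so as to obtain a collision with $x=0$. The modified parameters have the same reduction as $(h,L)$, so they are still generic over $k$. This will contradict Corollary \ref{pairs}.

\emph{A cut-off polynomial.} There are at most four times. Let $P_\infty(t)=\prod(1-t/s)$, where $s$ runs over the unbounded ones, and let $P_0(t)=\prod(t-s)$, where $s$ runs over the bounded ones. Since $P_\infty\equiv 1\pmod\m$, it is invertible in $\O[t]/(P_0)$. Its inverse is represented by a polynomial $P'\equiv 1\pmod \m$ of degree less than $\deg P_0$. If there is no bounded time, take $P'=1$. Then $\chi=1-P_\infty P'$ lies in $\m[t]$ and has degree at most $4$. It equals $1$ at the unbounded times and $0$ at the bounded ones.

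\emph{The translation.} Replace $g$ by $\tilde g=g+\chi x$, and let $\tilde\psi_t$ denote the modified maps. At an unbounded time $s$ we have
$$\tilde\psi_s(0)=\psi_s(x),\qquad \tilde\psi_s(x'-x)=\psi_s(x').$$
At a bounded time nothing changes. If all the times $t'_\beta$ are bounded, put $\tilde x'=x'$. Otherwise put $\tilde x'=x'-x$. We want
\begin{equation}\label{same}
\tilde\psi_{t'_\beta}(\tilde x')=\psi_{t'_\beta}(x')\qquad\text{for every block }\beta .
\end{equation}
This already holds, unless one of the times $t'_\beta$ is unbounded and the other one, say $s$, is bounded.

\emph{The linear part.} In this last case we also modify $e$. The vector $v=x'+g(s)$ is unbounded. After division by a suitable scalar, $v-x$ and $v$ become unimodular vectors of $\O^d$ which are congruent modulo $\m$. As $d\geq 2$, there is a matrix $\gamma\in SL_d(\O)$ with $\gamma\equiv 1\pmod\m$ and $\gamma(v-x)=v$.

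The generic curve $e$ misses the non-smooth locus of $E$, since this locus has codimension at least $2$. By Hensel's lemma, there is $\epsilon\in\m^{\gamma_1}$ with $E(e(s)+\epsilon)=E(e(s))\gamma$. Replace $e$ by $e+(1-\chi)\epsilon$. This changes nothing at the unbounded times, and now $\tilde\psi_s(x'-x)=E(e(s))v=\psi_s(x')$. So \eqref{same} holds in all cases.

\emph{The equations.} Let $\tilde F$ be the modified family, and put
$$\Delta_\beta=F(x,t_\beta)-F(x',t'_\beta),\qquad \tilde\Delta_\beta=\tilde F(0,t_\beta)-\tilde F(\tilde x',t'_\beta).$$
If $t_\beta$ is unbounded, then $\tilde\Delta_\beta=\Delta_\beta$, and $L_{I_\beta}\tilde\Delta_\beta=0$.

If $t_\beta$ is bounded, then $\tilde\Delta_\beta-\Delta_\beta$ is bounded, and so is $L_{I_\beta}\tilde\Delta_\beta$. On the other hand $\tilde\Delta_\beta$ is unbounded, because $F$ is finite and $x'$ is unbounded. Choose an unbounded coordinate of $\tilde\Delta_\beta$. By changing the corresponding column of $L_{I_\beta}$ by elements of $\m$, we can arrange that $L_{I_\beta}\tilde\Delta_\beta=0$.

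We have obtained a collision between $0$ and $\tilde x'\neq 0$, as required. The last assertion follows, since the generic points of $R_\mu$ lift to collisions.
\end{proof}

\subsection{Limits at infinite time}
The closure $R_\mu$ contains pairs which collide only in the limit, when some times tend to infinity. We have no explicit description of these pairs. What we can show is that the condition coming from the infinite times is invariant under translation and does not involve the low coefficients.

\begin{lem}\label{limit}
Let $Z$ be either $X\times X$ or its blow-up along the diagonal, with the diagonal action of translations. Let $Q$ be a $k$-variety and $1\leq s\leq 4$. Let $\Sigma\subset H\times Q\times Z\times\A^s$ be a constructible subset with the following properties:
\begin{enumerate}[(a)]
\item whether $(h,q,z,t_1,\ldots,t_s)$ lies in $\Sigma$ depends on $h$ only through the values $h(t_1),\ldots,h(t_s)$;
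\item $\Sigma$ is invariant under $(g,z)\mapsto(g-w,z+w)$ for all $w\in X$.
\end{enumerate}
Let $\Sigma^\infty\subset H\times Q\times Z$ be the fibre over $(\infty,\ldots,\infty)$ of the closure of $\Sigma$ in $H\times Q\times Z\times(\PP^1)^s$. Then $\Sigma^\infty$ is invariant under all changes of the low coefficients, and under translations of $z$ alone.
\end{lem}

\begin{proof}
A geometric point of $\Sigma^\infty$ is the reduction of a point of $\Sigma$ over a valued field, in which all the $t_j$ are unbounded. Let $\pi(t)$ be a vector of polynomials of degree at most $N-4$ with constant coefficients. Adding
$$\pi(t)\prod_j(1-t/t_j)$$
to $a$ or to $g$ keeps this point in $\Sigma$, by (a). The effect on the reduction is to add $\pi$ to $a$ or to $g$. So $\Sigma^\infty$ is invariant under these operations. It is also invariant under the operations in (b). Combining (b) with the addition of the constant $w$ to $g$ gives invariance under translations of $z$.
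\end{proof}

\begin{cor}\label{edges}
For each $\mu$ and each set $J$ of blocks, there is a closed subset $D_{\mu,J}\subset\A^d$ defined over $K^\sharp$, with
$$\dim D_{\mu,J}\leq d+2|J|-|I_J|,$$
such that the following holds. For each $(x,x')\in R_\mu(\Kb)$ with $x\neq x'$, there is a set $J$ such that $x'-x\in D_{\mu,J}$ and such that \eqref{collide} holds, at suitable times in $\Kb$, for all blocks not in $J$.
\end{cor}

\begin{proof}
Put $D_{\mu,\emptyset}=\A^d$. For $J\neq\emptyset$, apply Lemma \ref{limit} with $Q=GL_n$ and $Z=X\times X$ to the set $\Sigma$ of $J$-collisions for varying $(h,L)$. Properties (a) and (b) are visible in \eqref{defF}.

Taking closures commutes with passing to the generic fibre over $H\times Q$. So by Corollary \ref{pairs}, the generic fibre of $\Sigma^\infty$ has dimension at most $2d+2|J|-|I_J|$. By Lemma \ref{limit}, it is defined over $K^\sharp$ and has the form $\{(x,x')\mid x'-x\in D_{\mu,J}\}$. This gives the dimension bound.

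A point $(x,x')$ of $R_\mu$ is the reduction of a collision in which both points are bounded. By \eqref{monic}, the two times of any block are either both bounded or both unbounded. Let $J$ be the set of blocks with unbounded times. Then $x'-x\in D_{\mu,J}$, and the equations of the other blocks can be reduced modulo $\m$.
\end{proof}

\subsection{The equivalence classes}
Let $R$ be the equivalence relation on $X(\Kb)$ generated by all the $R_\mu$, for $\mu=(L_\nu,i)$ with $1\leq\nu\leq r$ and $1\leq i\leq n$.

\begin{prop}\label{classes}
Every class of $R$ has at most $d+1$ points. The relation $R$ is a closed subset of $X\times X$, finite over each factor.
\end{prop}

\begin{proof}
Suppose that some class has at least $d+2$ points. Then there are distinct points $z_0,\ldots,z_{d+1}$ such that each $z_j$ with $j\geq 1$ satisfies $(z_{\pi(j)},z_j)\in R_{\mu_j}$, for some $\pi(j)<j$ and some $\mu_j$. Let $J_j$ be a set of blocks given by Corollary \ref{edges} for this pair, and let $\iota_j$ be the number of rows in these blocks. There are finitely many choices for the data $\pi(j),\mu_j,J_j$, and we fix one.

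Let $C$ be the variety whose points consist of distinct $z_0,\ldots,z_{d+1}$ with $z_j-z_{\pi(j)}\in D_{\mu_j,J_j}$, together with two times for each $j$ and each block of $\mu_j$ outside $J_j$. It is defined over $K^\sharp$, and
$$\dim C\leq m_0,\qquad\dim C\leq d+\sum_{j=1}^{d+1}(d+4-\iota_j).$$

For each $j$, the blocks outside $J_j$ impose $n-1-\iota_j$ equations \eqref{collide}. These prescribe, in terms of values of $F$ at $z_{\pi(j)}$, the results of applying distinct rows of an invertible matrix to values of $F$ at $z_j$. No value at $z_j$ occurs in the equations of smaller index. The whole system therefore has rank $\sum_j(n-1-\iota_j)$. By Lemma \ref{count}, its solution set has dimension at most
$$d+(d+1)(d+5-n)\leq -1.$$
This is a contradiction.

It follows that $R$ is the union of the diagonal and of the composites of at most $d$ of the relations $R_\mu$. These composites are closed and finite over each factor by Proposition \ref{proper}.
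\end{proof}

\section{A partition of unity}\label{partition}

\subsection{The conductors}
Let $W_\mu\subset X$ be the zero set of $\cond_\mu$, and put $W_\nu=\bigcup_iW_{(L_\nu,i)}$.

\begin{lem}\label{avoid}
Let $x\in X(\Kb)$ and $\mu=(L,i)$. If $L$ is generic over $k(h,x)$, then $x\notin W_\mu$.
\end{lem}

\begin{proof}
Let $Z$ be the blow-up of $X\times X$ along the diagonal. A point $z\in Z$ is a pair $(y,y+s\ell)$ together with the direction $[\ell]\in\PP^{d-1}$, where $s=0$ is allowed. We say that $z$ lies over $y$. Put
$$\delta F(z,t)=\frac{F(y+s\ell,t)-F(y,t)}{s}.$$
For $s=0$ this is the derivative along $\ell$. The vector $\delta F(z,t)$ is defined up to a scalar, and it is never zero because $F(\cdot,t)$ is an embedding.

The morphism $(M_\mu,\bt)$ is finite by Lemma \ref{finite}. By Nakayama's lemma, a zero $(y,\bt)$ of the conductor of $B_\mu[\bt]\subset A[\bt]$ lies in a fibre of length at least two. So there is a point $z\in Z$ over $y$ with
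\begin{equation}\label{equal}
L_{I_\beta}\,\delta F(z,t_\beta)=0
\end{equation}
for all blocks $\beta$. Hence $W_\mu$ is contained in the closure of the set of these points $y$.

Suppose that $x\in W_\mu$. Then there is a solution of \eqref{equal} over a valued field extending $\Kb$ in which $y$ is bounded and reduces to $x$. The point $y+s\ell$ is bounded as well, by Proposition \ref{proper}. Since $Z$ is proper over $X\times X$, the point $z$ has a reduction $\bar z$, which lies over $x$. Let $J$ be the set of blocks for which $t_\beta$ is unbounded, and let $\kappa$ be the algebraic closure of $k(h,L_{I_J},x)$.

We claim that $\bar z$ lies in a $\kappa$-variety $Z_x$ of dimension at most $d+|J|-|I_J|$. If $J=\emptyset$, take all the points of $Z$ over $x$. Otherwise, apply Lemma \ref{limit} to the set $\Sigma$ defined by \eqref{equal} for $\beta\in J$, with $Q$ the space of matrices $L_{I_J}$. As $\delta F\neq 0$, each row of $L_{I_J}$ is subject to one nontrivial linear condition. So the generic fibre of $\Sigma$ over $H\times Q$, and hence that of $\Sigma^\infty$, has dimension at most $2d+|J|-|I_J|$. The latter fibre is invariant under translations and contains $\bar z$. Its part over $x$ is the required $Z_x$.

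The equations \eqref{equal} for $\beta\notin J$ can be reduced modulo $\m$. The points of $Z_x$, together with one time for each block outside $J$, form a $\kappa$-variety of dimension at most $d+2-|I_J|$. The remaining $n-1-|I_J|$ rows of $L$ are generic over $\kappa$, and each is subject to one nontrivial linear condition. So the set of solutions has dimension at most $d+3-n<0$, a contradiction.
\end{proof}

\begin{prop}\label{cover}
No class of $R$ meets all the sets $W_1,\ldots,W_r$.
\end{prop}

\begin{proof}
By Proposition \ref{classes}, a class is connected by at most $d$ pairs belonging to relations $R_\mu$. Let $\Lambda$ be the set of matrices $L_\nu$ used by these pairs. Let $K'$ be the field generated over $k(h,\Lambda)$ by the coordinates of all the points of the class.

By Proposition \ref{proper}, each point of the class is algebraic over $k(h,\Lambda)$ and any one of the points. So $K'$ has transcendence degree at most $d$ over $k(h,\Lambda)$. There are at least $r-d=d+1$ matrices $L_\nu$ outside $\Lambda$, and together they are generic over $k(h,\Lambda)$. Hence one of them is generic over $K'$. For this index $\nu$, Lemma \ref{avoid} shows that the class does not meet $W_\nu$.
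\end{proof}

\subsection{Invariant functions}\label{frobenius}
We now assume that $k$ has characteristic $p>0$. We need two results of Koll\'ar.

\begin{thm}\label{kollar}
Let $\kappa$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}[(i)]
\item Let $V$ be an affine $\kappa$-variety. Let $S\subset V\times V$ be a closed subset, finite over each factor, whose points form an equivalence relation. Then there is a finite surjective morphism $V\to Y$ to an affine $\kappa$-scheme of finite type, whose fibres are the classes of $S$.
\item Let $B\subset B'$ be a finite extension of finitely generated $\kappa$-algebras which is injective on $\kappa$-points. Then $v^{p^s}\in B$ for all $v\in B'$ and all large $s$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is \cite[Theorem 6]{Kollar12}; the quotient is affine by Chevalley's theorem. Part (ii) says that a finite universal homeomorphism is a factor of a power of the Frobenius morphism \cite[Proposition 6.6]{Kollar97}.
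\end{proof}

\begin{prop}\label{unity}
There are $u_1,\ldots,u_r\in K[x]$ satisfying the hypotheses of Corollary \ref{criterion} for $F$ and $L_1,\ldots,L_r$.
\end{prop}

\begin{proof}
The problem is to write $1$ as a sum of elements of $r$ given $K$-subspaces of $K[x]$. The formation of these subspaces commutes with extension of the field, so we may work over $\Kb$.

By Proposition \ref{classes} and Theorem \ref{kollar}(i), there is a finite morphism $q:X\to Y$, with $Y$ affine, whose fibres are the classes of $R$. The sets $q(W_\nu)$ are closed, and their intersection is empty by Proposition \ref{cover}. So there are functions $v_1,\ldots,v_r$ on $Y$ such that $\sum v_\nu=1$ and $v_\nu$ vanishes on $q(W_\nu)$. We regard them as functions on $X$ and put $u_\nu=v_\nu^{p^s}$. Then $\sum u_\nu=1$ for every $s$, and $u_\nu\in\cond_{(L_\nu,i)}$ for large $s$.

If $M_\mu(x,\bt)=M_\mu(x',\bt')$, then either $x=x'$ or $(x,x')\in R_\mu$. So $v_\nu$ is constant on the fibres of $M_\mu$. Since $M_\mu$ is finite, the extension $B_\mu\subset B_\mu[v_\nu]$ is finite and injective on $\Kb$-points. By Theorem \ref{kollar}(ii), we have $u_\nu\in B_\mu$ for large $s$. There are only finitely many $\mu$ and $\nu$, so one value of $s$ works for all of them.
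\end{proof}

\section{The main theorem}\label{principal}

\begin{thm}\label{main}
Let $k$ be an infinite field of positive characteristic and let $n\geq d+6$. For every closed embedding $f:\A^d_k\to\A^n_k$, there is a tame automorphism $\varphi$ of $\A^n_k$ such that $\varphi\circ f(x)=(x,0)$.
\end{thm}

\begin{proof}
For $d\leq 1$ we have $n\geq 2d+2$, and the classical proof uses only linear and elementary automorphisms \cite{Srinivas}. So assume $d\geq 2$. After a translation, $f(0)=0$, and we can form the family $F$ of Section \ref{generic} over the field $K$.

By Proposition \ref{unity} and Corollary \ref{criterion}, we have $F(0)\sim F(1)$ over $K$. The automorphisms $\Phi_a$ and the translations are tame, so \eqref{defF} gives $f\circ\psi_1\sim f_0\circ\psi_0$. Hence
$$f\sim f_0\circ\psi_0\circ\psi_1^{-1}.$$
The right-hand side is an injective affine linear map. It follows that $f\sim(x,0)$ over $K$.

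Write the resulting automorphism as a product of linear and elementary ones. The finitely many coefficients of these factors and of their inverses are rational functions on $H\times(GL_n)^r$. This variety is open in an affine space and $k$ is infinite, so they are all defined at some $k$-point. Specializing at that point gives $\varphi$.
\end{proof}

\begin{rem}
Sections \ref{time} to \ref{collisions} and Proposition \ref{cover} hold in any characteristic. In characteristic zero, however, a finite equivalence relation need not have a quotient (see the examples in \cite{Kollar12}). We do not know whether the functions $u_\nu$ exist in that case.
\end{rem}

We finish with three consequences. In all of them, $k$ is an infinite field of positive characteristic. The first is the algebraic form of the theorem.

\begin{cor}\label{epi}
Let $I\subset k[y_1,\ldots,y_n]$ be an ideal of height $c\geq 6$ whose quotient is a polynomial ring over $k$. Then $I$ is generated by $c$ members of a tame system of coordinates.
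\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the corresponding embedding. The last $c$ components of $\varphi$ generate $I$.
\end{proof}

The second says that embeddings, and even automorphisms, become trivial after a stabilization which does not depend on the dimension.

\begin{cor}
A closed embedding $\A^d_k\to\A^{d+c}_k$ with $c<6$ becomes tamely rectifiable after adding $6-c$ zero coordinates. In particular, for every automorphism $\theta$ of $\A^d_k$ there is a tame automorphism $\Theta$ of $\A^{d+6}_k$ with $\Theta(x,0)=(\theta(x),0)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the stabilized embedding. For the second assertion, take the embedding $x\mapsto(\theta(x),0)$ and let $\Theta=\varphi^{-1}$.
\end{proof}

The third concerns the algebras $k[y][T,I/T^m]$, which Asanuma \cite{Asanuma} attached to the ideal $I$ of an embedded affine space. Starting from a non-rectifiable line in the plane, Gupta \cite{Gupta} showed that such algebras give counterexamples to Zariski cancellation in positive characteristic. This cannot happen in codimension at least six.

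\begin{cor}
Let $I$ be as in Corollary \ref{epi} and let $m\geq 1$. Then $k[y][T,I/T^m]$ is a polynomial ring in $n$ variables over $k[T]$.
\end{cor}

\begin{proof}
By Corollary \ref{epi}, we may assume that $I=(y_1,\ldots,y_c)$. The algebra is then freely generated over $k[T]$ by $y_1/T^m,\ldots,y_c/T^m,y_{c+1},\ldots,y_n$.
\end{proof}

\end{document}
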